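\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}\newcommand{\dC}{\mathbb C}\newcommand{\dH}{\mathbb H}
\newcommand{\dL}{\mathbb L}\newcommand{\dM}{\mathbb M}\newcommand{\dN}{\mathbb N}
\newcommand{\dO}{\mathbb O}\newcommand{\dP}{\mathbb P}\newcommand{\dQ}{\mathbb Q}
\newcommand{\dU}{\mathbb U}\newcommand{\dV}{\mathbb V}\newcommand{\dW}{\mathbb W}
\newcommand{\dZ}{\mathbb Z}
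\newcommand{\bG}{\mathbf G}\newcommand{\bR}{\mathbf R}\newcommand{\bU}{\mathbf U}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\rH}{\mathrm H}\newcommand{\rU}{\mathrm U}\newcommand{\rd}{\,\mathrm d}
\newcommand{\sL}{\mathscr L}\newcommand{\tS}{\mathtt S}\newcommand{\tc}{\mathtt c}
\newcommand{\one}{\mathbf 1}\newcommand{\ol}{\overline}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\As}{As}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A horizontal Gross--Zagier formula for Rankin--Selberg product}
\author{Claude}
\date{Autonomous unpublished manuscript}

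\begin{abstract}
We prove a Gross--Zagier formula of Mazur--Tate type for the diagonal cycle on the Shimura variety of $\rU(n)\times\rU(n+1)$. It identifies a $p$-adic limit of first derivatives of twisted central $L$-values with a height of the Abel--Jacobi class of the cycle. The formula holds for every $n$, every prime $p$, every CM extension $E/F$ with $F\neq\dQ$, and every conjugate self-dual cuspidal representation of minimal weight and root number $-1$. There is no hypothesis on ramification or ordinarity. Under a mild condition on the Galois representation we show that these heights are nondegenerate, which gives a necessary and sufficient condition, in terms of $L$-values, for the class to be nonzero. We deduce cases of the Abel--Jacobi form of the arithmetic Gan--Gross--Prasad conjecture in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

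The formula of Gross and Zagier \cite{GZ86} shows that a Heegner point has infinite order exactly when an $L$-function has a simple central zero. Perrin-Riou \cite{PR87} proved a version in which the derivative is taken along the cyclotomic $\dZ_p$-extension. At about the same time, Mazur and Tate \cite{MT87} proposed to differentiate $L$-values along a finite abelian extension, by viewing the twisted central values as one element of a group ring.

In higher rank, the Heegner point is replaced by the diagonal cycle on a product of unitary Shimura varieties. Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be a conjugate self-dual cuspidal representation of $\GL_n\times\GL_{n+1}$ over a CM field $E$, of minimal weight and with root number $-1$. The cycle has a $p$-adic Abel--Jacobi class $\kappa\in\rH^1(E,\dV)$, where $\dV$ is the part of the middle cohomology that belongs to $\Pi$. The arithmetic Gan--Gross--Prasad conjecture \cite{GGP12,Zha12}, in its Abel--Jacobi form \cite{LTXZZ}, predicts that
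\begin{equation}\label{eq:aggp}
\kappa\neq0\iff L'(\tfrac12,\Pi_n\times\Pi_{n+1})\neq0.
\end{equation}
Liu \cite{Liu} interpolated these classes along the anticyclotomic tower. He conjectured that their cyclotomic heights are derivatives of a $p$-adic $L$-function, and that they are generically nonzero \cite[Conjectures 7.16 and 7.11]{Liu}.

The strongest result in this direction is the $p$-adic Gross--Zagier formula of Disegni and Zhang \cite{DZ}. It has two limitations. First, it needs local information at the bad places. Thus $E$ must be unramified over its maximal totally real subfield $F$, the places above $2p$ must split, $\Pi$ must be unramified and ordinary at $p$, one needs $p>2n$ if $n>1$, and the ramification of $\Pi$ is restricted everywhere else. Second, it gives only a sufficient condition for $\kappa\neq0$, because cyclotomic heights are not known to be nondegenerate.

In this article we show that both limitations disappear if one differentiates in a tame direction. Assume $F\neq\dQ$, and let $p$ be any prime. Write $\sL(\Pi\otimes\xi)$ for the central value twisted by a character $\xi$, normalized as in the Ichino--Ikeda formula. For a homomorphism $\lambda\colon E^\times\backslash\dA_E^\times\to\dZ/p^m$, the Mazur--Tate derivative is
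\[
\partial_\lambda\sL(\Pi)=\sum_{\zeta^{p^m}=1,\ \zeta\neq1}\frac{\sL(\Pi\otimes\zeta^\lambda)}{\zeta^{-1}-1}.
\]
We consider sequences $(\lambda_i)$ in which each $\lambda_i$ is ramified at a single prime, the Frobenius elements of these primes converge to some $g\in\Gal(\ol\dQ/E)$, and $\lambda_i$ is eventually trivial at each fixed place (Definition \ref{de:horizontal}). We show in Theorem \ref{th:formula} that, if $g$ has no nonzero fixed vector in $\dV$, then $p$-adically
\[
\lim_{i\to\infty}\partial_{\lambda_i}\sL(\Pi)=C\cdot\det(1-g^{-1}\mid\dW)\cdot h_g(\kappa,\kappa^\vee).
\]
Here $\dW$ is the Galois representation of $\Pi$, the class $\kappa^\vee$ belongs to $\Pi^\vee$, and $h_g$ is the height of Definition \ref{de:height}. The constant $C$ is nonzero and does not depend on $\Pi$, $p$ or $g$.

Say that $\Pi$ has \emph{horizontal rank one} if the derivatives do not tend to zero along some such sequence. This condition involves central $L$-values only. By Theorem \ref{th:criterion},
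\[
\text{$\Pi$ has horizontal rank one}\iff\kappa\neq0.
\]
The implication $\Rightarrow$ is unconditional. The converse holds under condition $(\dagger)$ of Notation \ref{no:dagger}, for instance when $\dV$ is irreducible and not orthogonal. To our knowledge, this is the first necessary and sufficient criterion for the nonvanishing of $\kappa$ when $\Pi$ is cuspidal and $n>1$. At the primes that are admissible in the sense of \cite{LTXZZ}, horizontal rank one then forces the Bloch--Kato Selmer group to have dimension one (Corollary \ref{co:selmer}).

Since the criterion goes both ways, a factorization of $L$-functions gives a relation between cycles on different Shimura varieties. In Theorem \ref{th:sym} we use this to prove \eqref{eq:aggp}, for every $n$, for products $\Sym^{n-1}\times\Sym^n$ of a Hilbert modular form of weight two. We exclude the case where exactly one factor of the $L$-function vanishes at the center and that factor has degree greater than two. One of the two implications uses the expected isomorphism $\dV\simeq\dW$.

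The proof follows Zhang's relative trace formula approach \cite{Zha12}, as does \cite{DZ}. Its deepest input is the arithmetic fundamental lemma \cite{Zha21,MZ}. The new point is that a character which is trivial at every bad place does not see the local heights there, nor the derivatives of orbital integrals there, and that such characters still suffice to detect $\kappa$. At the ramified prime we use a tame version of Perrin-Riou's norm argument \cite{PR87}. Test functions close to those of Lemma \ref{le:regular} occur in \cite{DZ}, and Lemma \ref{le:tame} is related to the tame norm relation of \cite{LS}. For elliptic curves, the numbers $\partial_\lambda\sL$ are those studied by Kurihara \cite{Kur14}. The word ``horizontal'' is taken from \cite{KN}.

We do not prove the conjectures of \cite{Liu} themselves. The cyclotomic logarithm is nontrivial at the bad places, so our method does not apply to it. Remark \ref{re:iwasawa} explains what we obtain along the anticyclotomic tower.

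\subsection*{Notation and conventions}

\begin{itemize}
\item $E/F$ is a CM extension inside $\dC$ with $F\neq\dQ$. Its conjugation is $\tc$, its quadratic character is $\eta$, and $\widetilde E$ is the Galois closure of $E$ over $\dQ$. Put $\Gamma_E\coloneqq\Gal(\ol\dQ/E)$.

\item We identify $\dC$ with $\dL\coloneqq\ol\dQ_p$ by a fixed isomorphism, and write $\dO$ for the ring of integers of $\dL$. Each Galois representation, lattice or cohomology class comes from a finite extension of $\dQ_p$.

\item $\epsilon$ is the cyclotomic character. We fix a generator $(\zeta_m)_m$ of $\dZ_p(1)$, and use it to regard elements of $\dL(1)$ as numbers. ``Pure'' means pure at almost all places.

\item Haar measures on groups over $\dA_F^\infty$ are products of rational local measures, almost all of which give the integral points volume $1$.

\item As in \cite{Liu,DZ}, we use the endoscopic classification for unitary groups \cite{Mok15,KMSW}.
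\end{itemize}

\section{Gan--Gross--Prasad cycles}

Fix $n\geq1$. For $N=n,n+1$, let $\Pi_N$ be a conjugate self-dual cuspidal automorphic representation of $\GL_N(\dA_E)$ of minimal weight. This means that its archimedean components are induced from $(\arg^{1-N},\arg^{3-N},\dots,\arg^{N-1})$, where $\arg z=z/|z|$. Put $\Pi\coloneqq\Pi_n\boxtimes\Pi_{n+1}$. For a Hecke character $\xi$ of $E$ of finite order, put
\[
\sL(\Pi\otimes\xi)\coloneqq\frac{\prod_{j=1}^{n+1}L(j,\eta^j)\cdot L(\frac12,(\Pi_n\otimes\xi)\times\Pi_{n+1})}{4\,L(1,\Pi_n,\As^{(-1)^n})\,L(1,\Pi_{n+1},\As^{(-1)^{n+1}})},
\]
without archimedean factors. We assume that $\Pi$ is \emph{incoherent}, that is, its root number is $-1$. Then $\sL(\Pi)=0$.

Let $\dW\coloneqq\rho_{\Pi_n}\otimes\rho_{\Pi_{n+1}}(n)$. It is semisimple, Hodge--Tate and pure of weight $-1$. If $w$ is a good place of $E$ with arithmetic Frobenius $\sigma$, then
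\begin{equation}\label{eq:euler}
P_w\coloneqq L(\tfrac12,\Pi_{n,w}\times\Pi_{n+1,w})^{-1}=\det(1-\sigma^{-1}\mid\dW)\in\dO.
\end{equation}

We recall the following from \cite[\S2, \S7]{Liu}. There is a hermitian space $V_n$ of signature $(n-1,1)$ at the given real place and $(n,0)$ at the others, with the property below. Put $V_{n+1}=V_n\oplus Ee$ with $e$ of norm $1$, put $G=\rU(V_n)\times\rU(V_{n+1})$, and let $H\simeq\rU(V_n)$ be the diagonal subgroup. Then $\Pi^\infty$ is the base change of a tempered representation $\pi$ of $G(\dA_F^\infty)$ such that $\pi$ and $\pi^\vee$ each have a nonzero $H(\dA_F^\infty)$-invariant linear form, unique up to scalar. We choose these forms $\ell$ and $\ell^\vee$ so that
\[
\ell(\varphi)\ell^\vee(\varphi^\vee)=\prod_{v\nmid\infty}\sL_v^{-1}\int_{H(F_v)}\langle\pi_v(h)\varphi_v,\varphi_v^\vee\rangle\rd h,
\]
where $\sL_v$ is the Euler factor of $4\sL(\Pi)$ at $v$.

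Let $X_K$ and $Y_J$ be the Shimura varieties of $G$ and $H$ of neat levels $K$ and $J$. They are smooth and projective over $E$, of dimensions $2n-1$ and $n-1$.

\begin{notation}
Let $\phi$ be a finitely supported function on $G(\dA_F^\infty)/K$.
\begin{enumerate}
\item We define a cycle $Z(\phi)$ of codimension $n$ on $X_K$, linear in $\phi$. For $\phi=\one_{xK}$ it is $\vol(J)$ times the direct image of $[Y_J]$ under translation by $x$, for any open $J\subseteq H(\dA_F^\infty)\cap xKx^{-1}$.
\item For $\varphi\in\pi^K$, put $\phi\varphi\coloneqq\sum_x\phi(x)\pi(x)\varphi$.
\item Hecke operators $t$ act on the left on cohomology, and by transposition on the right on cycles. Thus $Z(\phi)t=Z(\phi*t)$.
\end{enumerate}
\end{notation}

Put $\dH\coloneqq\rH^{2n-1}(\ol X_K,\dL(n))$ and
\[
\dV\coloneqq\Hom_{G(\dA_F^\infty)}\bigl(\pi,\varinjlim_K\rH^{2n-1}(\ol X_K,\dL(n-1))\bigr)^\vee.
\]
Then $\dV$ is Hodge--Tate and pure of weight $-1$. By Poincar\'e duality, each $\varphi\in\pi^K$ gives a map $\varphi_*\colon\dH\to\dV$. We identify the analogous space for $\pi^\vee$ with $\dV^\vee(1)$ in such a way that
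\begin{equation}\label{eq:poincare}
\langle a,b\rangle=\vol(K)\sum_j\langle\varphi_{j*}a,\varphi^\vee_{j*}b\rangle
\end{equation}
for all $a\in\dH$ and all $b$ in the summand of $\dH$ that belongs to $\pi^\vee$. Here $(\varphi_j)$ and $(\varphi_j^\vee)$ are dual bases of $\pi^K$ and $(\pi^\vee)^K$.

By \cite[Lemma 7.1]{Liu}, some spherical Hecke operator $t_0$ acts as the identity on $\pi^K$ and makes every cycle of codimension $n$ homologically trivial. The class $\varphi_*\AJ(Z(\phi)t_0)$ does not depend on $t_0$, since spherical operators commute. As $Z$ is compatible with translations and with change of level, this class depends only on the vector $\phi\varphi$, and it is $H(\dA_F^\infty)$-invariant in that vector.

\begin{definition}
We denote by $\kappa=\kappa_\Pi\in\rH^1(E,\dV)$ the class such that
\begin{equation}\label{eq:kappa}
\varphi_*\AJ(Z(\phi)t_0)=\ell(\phi\varphi)\cdot\kappa
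\end{equation}
for all $K$, $\phi$ and $\varphi$. We define $\kappa^\vee\in\rH^1(E,\dV^\vee(1))$ in the same way from $(\pi^\vee,\ell^\vee)$.
\end{definition}

\begin{lem}\label{le:conjugate}
There is an isomorphism $\dV^\tc\simeq\dV^\vee(1)$ that takes $\kappa^\tc$ to $\kappa^\vee$.
\end{lem}

\begin{proof}
Choose an orthogonal basis of $V_n$. Conjugation of coordinates defines an automorphism $\vartheta$ of $G$ that preserves $H$, and an antiholomorphic involution of the hermitian domain. Together they give an antiholomorphic isomorphism $X_K(\dC)\to X_{\vartheta K}(\dC)$. It descends to a $\tc$-linear isomorphism of canonical models, compatibly with the varieties $Y_J$; see \cite{BG17}. Moreover $\pi\circ\vartheta\simeq\pi^\vee$, by \cite{MVW} at nonsplit places and by the theorem of Gelfand and Kazhdan at split places. The lemma follows after rescaling, by the uniqueness of $\ell^\vee$.
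\end{proof}

\section{Horizontal derivative and height pairing}

Let $\cG\subseteq\Gamma_E$ be the normal subgroup that fixes $\widetilde E$ and all $p$-power roots of all elements of $E^\times$.

\begin{definition}\label{de:horizontal}
A \emph{horizontal sequence with limit $g\in\cG$} is a sequence of continuous homomorphisms $\lambda_i\colon E^\times\backslash\dA_E^\times\to\dZ/p^{m_i}$, with $m_i\to\infty$, that has the following properties.
\begin{enumerate}
\item $\lambda_i$ is ramified at exactly one place $w_i$. The residue characteristic $q_i$ of $w_i$ splits completely in $E$, and $q_i\equiv1\bmod p^{m_i}$.
\item There are places $\widetilde w_i\mid w_i$ of $\ol\dQ$, with arithmetic Frobenius elements $\sigma_i\to g$, such that $a^{(q_i-1)/p^{m_i}}\equiv\zeta_{m_i}^{\lambda_i(a)}\bmod\widetilde w_i$ for every unit $a$ of $E_{w_i}$.
\item For every place $v$ of $E$, we have $\lambda_i(E_v^\times)=0$ for all large $i$.
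\end{enumerate}
\end{definition}

\begin{lem}\label{le:sequence}
Every $g\in\cG$ is the limit of a horizontal sequence.
\end{lem}

\begin{proof}
Exhaust the finite places of $E$ by increasing finite sets $\Sigma_i$ that generate the class group. By Chebotarev's theorem, we can choose $w_i\notin\Sigma_i$ with $\sigma_i\to g$, such that $q_i$ splits completely in $\widetilde E(\zeta_i)$ and every $\Sigma_i$-unit is a $p^i$-th power modulo $w_i$. The quotient of the id\`ele class group by the archimedean components, by the components at $\Sigma_i$, and by the local units away from $w_i$, is $O_{E_{w_i}}^\times$ modulo the closure of the $\Sigma_i$-units. Hence the formula in (2) defines $\lambda_i$, with $m_i=i$.
\end{proof}

When a horizontal sequence is given, we take $i$ large and drop it from the notation. The letter $c$ then denotes an integer that is independent of $i$ and may grow from line to line.

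\begin{definition}
Let $\theta_\lambda(\Pi)=\sum_a\theta_a[a]\in\dL[\dZ/p^m]$ be the element such that $\sum_a\theta_a\zeta^a=\sL(\Pi\otimes\zeta^\lambda)$ whenever $\zeta^{p^m}=1$. Put
\[
\partial_\lambda\sL(\Pi)\coloneqq\sum_{a=0}^{p^m-1}a\theta_a=\sum_{\zeta\neq1}\frac{\sL(\Pi\otimes\zeta^\lambda)}{\zeta^{-1}-1}.
\]
We say that $\Pi$ has \emph{horizontal rank one} (at $p$) if $\partial_{\lambda_i}\sL(\Pi)$ does not tend to $0$ in $\dL$ for some horizontal sequence.
\end{definition}

The map $\partial\colon\dO[\dZ/p^m]\to\dO/p^m$ given by $\sum\theta_a[a]\mapsto\sum a\theta_a$ satisfies the Leibniz rule with respect to the augmentation. In particular, it kills the square of the augmentation ideal.

We turn to heights. The class $\kappa^\vee$ defines an extension
\[
0\to\dL(1)\to\dN\to\dV\to0.
\]
If $\sigma\in\Gamma_E$ and $\epsilon(\sigma)$ is not an eigenvalue of $\sigma$ on $\dV$, there is a unique $\sigma$-equivariant retraction $\rho_\sigma\colon\dN\to\dL(1)$. It depends continuously on $\sigma$. We will see in \eqref{eq:images} that $\kappa$ lifts to $\rH^1(E,\dN)$. Let $\widetilde\kappa$ be a cocycle that represents a lift.

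\begin{definition}\label{de:height}
For $g\in\cG$ with $\dV^g=0$, put $h_g(\kappa,\kappa^\vee)\coloneqq\rho_g(\widetilde\kappa(g))$.
\end{definition}

This does not depend on $\widetilde\kappa$. Indeed $\rho_g\circ(g-1)=0$, and cocycles with values in $\dL(1)$ vanish on $\cG$ by Kummer theory. The construction is a limit form of the tame heights of \cite{MT87}, written with the mixed extensions of \cite{Nek93}.

\begin{notation}\label{no:dagger}
We will refer to the following condition.
\begin{itemize}
\item[$(\dagger)$] $\dV$ is a direct sum of pairwise nonisomorphic irreducible representations $\dU$, each satisfying $\dU^\tc\simeq\dU^\vee(1)$, and $\Hom_{\Gamma_E}(\Sym^2\dV,\dL(1))=0$.
\end{itemize}
By Lemma \ref{le:conjugate}, it holds if $\dV$ is irreducible and has no nonzero invariant symmetric form with values in $\dL(1)$. One expects that $\dV\simeq\dW$; see \cite[Hypothesis 7.4]{Liu}.
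\end{notation}

\begin{proposition}\label{pr:nondegenerate}
Assume $(\dagger)$ and $\kappa\neq0$. Let $\dW'$ be a semisimple Hodge--Tate representation of $\Gamma_E$, pure of weight $-1$. Then there exists $g\in\cG$ with $(\dV\oplus\dW')^g=0$ and $h_g(\kappa,\kappa^\vee)\neq0$.
\end{proposition}

\begin{proof}
Let $\dM$ be the extension of $\dL$ by $\dN$ defined by $\widetilde\kappa$. Let $\bG_1\subseteq\bG$ be the Zariski closures of $\cG\subseteq\Gamma_E$ acting on $\dM\oplus\dW'$. Let $\bR_1\subseteq\bR$ be their images in $\GL(\dV\oplus\dW'\oplus\dL(1))$. The group $\bR$ is reductive.

We first find $s\in\bG_1$ that acts by $-1$ on $\dV\oplus\dW'$. The group $\bR^\circ/(\bR^\circ\cap\bR_1)$ is reductive and solvable, so it is a torus. A character of this torus gives a Hodge--Tate character $\nu$ of an open subgroup of $\Gamma_E/\cG$. Conjugation acts on the Kummer part of that group through $\epsilon$, so $\log\nu$ vanishes on it. Hence $\nu=\epsilon^k$ on an open subgroup, and $k\in\dZ$ because $\nu$ is Hodge--Tate. It follows that $\bR_1\supseteq\bR^\circ\cap\ker\epsilon$. Now a suitable power of the semisimple part of a good Frobenius element generates a torus in $\bR^\circ$. The weights of its eigenvalues define a cocharacter of this torus, which acts by $z^{-1}$ on $\dV\oplus\dW'$ and by $z^{-2}$ on $\dL(1)$. Its value at $z=-1$ lies in $\bR_1$, and we let $s$ be a lift.

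Elements of $\bU\coloneqq\ker(\bG\to\bR)$ are unipotent matrices on $\dM$ with entries $(a,b,*)\in\dV\times\dV^\vee(1)\times\dL(1)$. Let $\dV_1$ and $\dV_2$ be the spaces of all $a$ and all $b$ that occur. As $\bR$ is reductive, these are the smallest subrepresentations from which $\kappa$ and $\kappa^\vee$ come. By Lemma \ref{le:conjugate} and $(\dagger)$, we have $\dV_2\simeq\dV_1^\tc\simeq\dV_1^\vee(1)$. Since $\dV$ is multiplicity free, $\dV_1\neq0$ and $\dV_2$ are in perfect duality.

The commutator of $(a,b,*)$ and $(a',b',*)$ is $(0,0,b(a')-b'(a))$. If it always vanished, then $(a,a')\mapsto b(a')$ would be a well-defined nonzero invariant symmetric form on $\dV_1$, contrary to $(\dagger)$. On the other hand, the commutator of $s$ with $(a,b,*)$ lies in $\bG_1$ and has the form $(-2a,-2b,*)$. So $\bG_1$ contains an element $(0,0,z)$ with $z\neq0$.

The formula for $h_g$ defines a regular function on the open subset of $\bG_1$ where $(\dV\oplus\dW')^g=0$. This subset contains $s$, and translation by $(0,0,z)$ adds $z$ to the function. So the function is not identically zero, and we conclude by the density of $\cG$ in $\bG_1$.
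\end{proof}

\section{Local test functions}

In this section we work at a split place where $\Pi$ is unramified, and suppress it from the notation. Thus $G=\GL_n\times\GL_{n+1}$ over a local field $k$, with ring of integers $O$, maximal ideal $\fp$ and residue cardinality $q$, and $\pi$ is an irreducible unitary unramified principal series. Let $B=TU$ and $\ol B$ be the upper and lower triangular Borel subgroups. Put $K=G(O)$, let $I$ be the upper Iwahori subgroup, and let $K(1)$ be the first congruence subgroup.

An element $(g_n,g_{n+1})$ is \emph{regular semisimple} if $g_n^{-1}g_{n+1}$ has no column or row eigenvector over $\ol k$ with last coordinate zero.

\begin{lem}\label{le:regular}
There exist $x_1,x_2\in G(k)$ such that $x_1Ix_2^{-1}$ consists of regular semisimple elements and
\[
\sum_j\ell(\pi(x_1)\varphi_j)\,\ell^\vee(\pi^\vee(x_2)\varphi_j^\vee)\neq0,
\]
where $(\varphi_j)$ and $(\varphi_j^\vee)$ are dual bases of $\pi^I$ and $(\pi^\vee)^I$.
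\end{lem}

\begin{proof}
Let $w_0=(w_n,w_{n+1})$ be the longest Weyl element. Put $x\coloneqq\left(1,\left(\begin{smallmatrix}w_n&\mathbf e\\0&1\end{smallmatrix}\right)\right)$, where $\mathbf e$ is the column with all entries $1$. Call $t\in T(k)$ \emph{strict} if, in both factors, the valuations of its entries strictly decrease. We will take $x_1=xt$ and $x_2=xt'w_0$ with $t$ and $t'$ strict.

\emph{Regularity.} Let $D\subseteq\dP^{n-1}\times\dP^n$ be the set of pairs of columns $(v,(v,0))$, and let $D^\vee$ be the analogous set of rows. Then $g$ is regular semisimple if and only if $gD\cap D$ and $D^\vee g\cap D^\vee$ are empty. For a nonzero vector $v$, let $\min v$ and $\max v$ be the first and the last index at which $|v_j|$ is maximal. For a pair of vectors, take the sum of the two values. The group $I$ preserves $\max$ on columns and $\min$ on rows.

We have $\max(t^{-1}v)\leq\min v$, and $x^{-1}$ takes $(v,0)$ to $(v_n,\dots,v_1,0)$. So $\max\leq n+1$ on $(xt)^{-1}D$. Reversing the coordinates gives $\max\geq n+2$ on $(xt'w_0)^{-1}D$.

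For rows we have $\min(rt)\geq\max r$, and $x$ takes $(r,0)$ to $r'=(r_n,\dots,r_1,\sum r_j)$. Here $\max r'\geq n+1-\min r$, and $\max r'=n+1$ if $\min r=\max r$. So $\min\geq n+2$ on $D^\vee xt$, and $\min\leq n+1$ on $D^\vee xt'w_0$. This proves regularity.

\emph{Nonvanishing.} We claim that the forms $\ell\circ\pi(xt)$, for $t$ strict, span the dual of $\pi^I$. The same claim for $\pi^\vee$ gives $t'$ such that $\ell^\vee\circ\pi^\vee(xt'w_0)$ is nonzero on the spherical vector. The claim for $\pi$ then gives $t$.

If $h\in H$ and $x^{-1}hx\in\ol B$, then $h$ is diagonal and fixes $\mathbf e$, so $h=1$. By counting dimensions, $(h,b)\mapsto hxb$ is an open immersion $H\times\ol B\to G$ over $O$. Therefore
\begin{equation}\label{eq:open}
xK(1)=(H\cap K(1))\,x\,(\ol B\cap K(1)).
\end{equation}
For dominant $s\in T(k)$, let $\mathtt U_s$ be the average of $\pi(us)$ over $u\in U(O)$. These are commuting operators on $\pi^I$. For $t$ strict we have $tU(O)t^{-1}\subseteq K(1)$, so \eqref{eq:open} gives $xtus\in H(k)xtsI$. Hence $\ell\circ\pi(xt)\circ\mathtt U_s=\ell\circ\pi(xts)$ on $\pi^I$.

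If the claim fails, the common kernel of our forms therefore contains a joint eigenvector $\varphi$ of the $\mathtt U_s$. The space $\pi^I$ is isomorphic to the Jacquet module of $\pi$. By second adjointness and the irreducibility of unitary principal series, each joint eigenspace is a line. More precisely, we may identify $\pi$ with the normalized induction of a unitary unramified character of $\ol B$ so that $\varphi$ is the $I$-fixed function with support $\ol B(k)U(O)$.

Put $\varphi'=\pi(xt)\varphi$. It is supported in $\ol B(k)x^{-1}K(1)$, and it takes exactly one nonzero value on $x^{-1}K(1)$. By \eqref{eq:open}, the function $h\mapsto\varphi'(x^{-1}h)$ on $H(k)$ has compact support and nonzero integral. The inner product on $\pi$ is given, up to a positive constant, by integration over the open $H(k)$-orbit. So $\int_{H(k)}\langle\pi(h)\varphi',\varphi'\rangle\rd h$ is a positive multiple of $|\int_{H(k)}\varphi'(x^{-1}h)\rd h|^2$. Thus $\ell(\varphi')\neq0$, a contradiction.
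\end{proof}

Now suppose that $p\nmid q$. Realize $\pi$ in its Whittaker model for a generic character of conductor $O$ that is trivial on $U\cap H$. Let $W^\circ$ be the spherical vector with $W^\circ(1)=1$. Put
\[
\Psi(W,\xi)\coloneqq\int_{(U\cap H)(k)\backslash H(k)}W(h)\xi(\det h)\rd h,
\]
where integral points have volume $1$. The form $\Psi(\cdot,1)$ is proportional to $\ell$, and $\Psi(W^\circ,1)=L(\frac12,\pi_n\times\pi_{n+1})$.

\begin{lem}\label{le:tame}
There exist a principal congruence subgroup $J\subseteq H(O)\cap K(1)$ and a function $\phi=\vol(J)^{-1}\sum_ja_j\one_{g_jK}$, with $a_j\in\dO$ and $J\subseteq g_jKg_j^{-1}$, such that $\Psi(\phi W^\circ,\xi)=1$ for every character $\xi$ of $k^\times$ that is trivial on $1+\fp$.
\end{lem}

\begin{proof}
This is the usual argument with the Kirillov model, keeping track of coefficients. Let $W_0$ be the $\GL_{n+1}$-component of $W^\circ$. We construct $\dO$-linear combinations $W_1,\dots,W_n$ of translates of $W_0$, and integers $r_j\geq1$, with the following property. Let $C_j\subseteq\GL_j(O)$ be the set of lower triangular matrices whose $l$-th row is congruent to $e_l$ modulo $\fp^{r_l}$ for all $l\leq j$. Then $W_j|_{\GL_j}$ is supported on $U_j(k)C_j$ and equals $1$ on $C_j$.

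Given $W_{j-1}$, choose $r_j$ so that the principal congruence subgroup of level $\fp^{r_j}$ fixes it. Average $W_{j-1}$ over the unipotent group of the $(j+1)$-st column, against the Fourier transform of the characteristic function $\Phi$ of $e_j+\fp^{r_j}O^j$. This is a finite sum with coefficients in $\dO$. The result satisfies $W_j(h)=\Phi(e_jh)W_{j-1}(h)$ for $h\in\GL_j(k)$. If $\Phi(e_jh)\neq0$, write $h=h'h''$, where $h''$ is the identity matrix with its last row replaced by $e_jh$. Then $h''$ fixes $W_{j-1}$ and $h'$ is mirabolic, so $W_j$ has the required property.

The zeta integral of $W_n$ against the spherical vector of $\pi_n$ is the volume of $U_n(k)\backslash U_n(k)C_n$, for every $\xi$ as in the statement. This volume is $\vol(J)$ times a power of $q$, for any principal congruence subgroup $J$. Take $J$ small and rescale.
\end{proof}

\section{Relative trace formula}

Put $G'=\Res_{E/F}(\GL_n\times\GL_{n+1})$, with subgroups $H_1=\Res_{E/F}\GL_n$ and $H_2=\GL_n\times\GL_{n+1}$. For $h=(h_n,h_{n+1})\in H_2$, put $\eta(h)=\eta(\det h_n)^{n-1}\eta(\det h_{n+1})^n$. For a regular semisimple $\gamma\in G'(F_v)$, a Schwartz function $f'_v$ and a function $\xi_v$ on $E_v^\times$, put
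\[
\Orb(\gamma,f'_v,\xi_v)\coloneqq\Omega_v(\gamma)\int_{H_1(F_v)}\int_{H_2(F_v)}f'_v(h_1^{-1}\gamma h_2)\,\xi_v(\det h_1)\,\eta(h_2)\rd h_2\rd h_1.
\]
Here $\Omega_v$ is the transfer factor, which satisfies the product formula.

Over $F$ or $F_v$, the regular semisimple orbits $\gamma$ correspond bijectively to pairs $(V_\gamma,\delta)$. Here $V_\gamma$ is a hermitian space of rank $n$, and $\delta$ is a regular semisimple double coset for the pair of unitary groups attached to $V_\gamma$. All stabilizers are trivial. Let $f_v$ be a function on the group attached to a space $V$. We say that $f'_v$ \emph{matches} $f_v$ if $\Orb(\gamma,f'_v,1)$ equals $\Orb(\delta,f_v)\coloneqq\iint f_v(h^{-1}\delta h')\rd h\rd h'$ when $V_\gamma\simeq V$, and vanishes otherwise. We use the following results.

\begin{itemize}
\item[(R1)] At a finite place, every $f_v$ has a match \cite{Zha14a}. At a split place one may take a multiple of $f_v\otimes\one_{K'}$, for any $K'$ under which $f_v$ is right invariant. At a real place, the function $1$ on the positive definite group has a match \cite[\S4]{BPLZZ}.

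\item[(R2)] For almost all inert $v$, the unit function $\one$ on $G'(F_v)$ matches the unit function on $G(F_v)$ \cite{Yun11,BP21c}. If $V_\gamma$ is the nonsplit space, then $\Orb(\gamma,\one,\val)=\Int_v(\delta)$ \cite{Zha21,MZ}. Here $\Int_v(\delta)$ is the intersection number of the diagonal cycle with its translate by $\delta$ in the product of two unitary Rapoport--Zink spaces.

\item[(R3)] For matching functions, the local relative characters of a distinguished tempered representation and of its base change agree, up to a nonzero constant that does not depend on the representation \cite{BP21a,BP21b}.

\item[(R4)] Fix a level. There is a multiplier $\mu'$ such that, for every $f'$ of that level, $\mu'\star f'$ acts on $\Pi$ as $f'$ does and maps the $L^2$-spectrum of $G'$ (modulo its split center) into $\Pi$. It is built from archimedean multipliers and from spherical Hecke operators at split places outside any given finite set. There are multipliers of the same kind on the unitary groups such that matching is preserved \cite[\S3, \S4]{BPLZZ}.
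\end{itemize}

For finitely supported functions $\phi_1,\phi_2$ on $G(\dA_F^\infty)/K$, put $f_{\phi_1,\phi_2}(g)\coloneqq\sum_x\phi_1(gx)\phi_2(x)$. The normalized relative character of $\pi$ at this function is
\[
\cJ(f_{\phi_1,\phi_2})=\vol(K)\sum_j\ell(\phi_1\varphi_j)\,\ell^\vee(\phi_2\varphi_j^\vee).
\]
Fix a split place $u$ of $F$ where $\Pi$ is unramified, and elements $x_1,x_2\in G(F_u)$ as in Lemma \ref{le:regular}.

\begin{lem}\label{le:data}
There exist a neat level $K=K^uI$, a finite set $\tS\ni u$ of finite places of $F$, Hecke operators $t_1,t_2$ supported at $\tS\setminus\{u\}$, and a Schwartz function $f'_\tS$ on $G'(F_\tS\times F_\infty)$, with the following properties. Put $\phi_j=\one_{x_jI}\otimes t_j$ and $f=f_{\phi_1,\phi_2}$.
\begin{enumerate}
\item $t_1$ annihilates $\rH^{2n-2}(\ol X_K,\dL)$, and $t_2$ is the square of an operator that acts on $\rH^*(\ol X_K,\dL)$ as the projector onto the $\pi^\vee$-isotypic part.
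\item $\cJ(f)=1$.
\item $f'_\tS$ has regular semisimple support at $u$. It matches $f_\tS\otimes1$, where $1$ is the constant function on the positive definite group at infinity.
\item $f'_\tS\otimes\one$ maps the $L^2$-spectrum into $\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $K^u$ so small that $\ell$ and $\ell^\vee$ are nonzero on $K^u$-fixed vectors. The cohomology of $X_K$ is a semisimple Hecke module. By the endoscopic classification, a constituent that agrees with $\pi$ away from $u$ is $\pi$ itself, and it occurs only in degree $2n-1$. The same holds for $\pi^\vee$. By the density theorem, we can therefore find $t_2$ as in (1) that acts as the identity on $(\pi^\vee)^K$. We can also find $t_1$ as in (1) with any prescribed action on $(\pi^u)^{K^u}$. By Lemma \ref{le:regular}, a suitable choice gives (2). Then (R1) gives (3).

Finally apply (R4). On the definite unitary group, the multiplier has the effect of multiplying $t_1$ by a spherical Hecke operator. Properties (1) and (3) are preserved once $\tS$ is enlarged, and so is (2), by (R3).
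\end{proof}

We fix these data. We enlarge $\tS$ so that it consists of all places above a finite set of rational primes containing $p$. We also require that, outside $\tS$, all data and measures are unramified and all statements made for almost all places hold.

Take a horizontal sequence, with $i$ so large that $\lambda$ is trivial above $\tS$. Let $\fq$ be the place of $F$ below $w$. We identify $G(F_\fq)$ with $(\GL_n\times\GL_{n+1})(E_w)$. Let $\phi_w$ be obtained from $\phi_1$ by replacing its component at $\fq$ with the function $\phi$ of Lemma \ref{le:tame}, and put $f_w\coloneqq f_{\phi_w,\phi_2}$.

For an inert place $v\notin\tS$, let $G^{(v)}$ be the group attached to the totally positive definite space that agrees with $V_n$ at all finite places except $v$. Put
\begin{equation}\label{eq:iv}
i_v\coloneqq\sum_\delta\Int_v(\delta)\prod_{v'\nmid v\infty}\Orb(\delta,f_{w,v'}),
\end{equation}
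where $\delta$ runs over the regular semisimple double cosets in $G^{(v)}(F)$. Here and below, the factors at $\tS$ are read as a single semilocal integral.

\begin{proposition}\label{pr:analytic}
There is a constant $C_0\neq0$, depending only on $E/F$, $V_n$ and the Haar measures, such that $\theta_\lambda(\Pi)\in p^{-c}\dO[\dZ/p^m]$ and
\[
C_0\cdot\partial_\lambda\sL(\Pi)\equiv\sum_{v\notin\tS\ \mathrm{inert}}i_v\cdot\lambda(\varpi_v)\mod p^{m-c}\dO.
\]
Here $\varpi_v$ is a uniformizer of $E_v$, and $i_v\in p^{-c}\dO$ for all $v$.
\end{proposition}

\begin{proof}
Let $f'$ be the function that equals $f'_\tS$ at $\tS\cup\infty$, equals $\phi\otimes\one$ at $\fq=w\ol w$, and is the unit function elsewhere. Its component at $\fq$ matches $f_{w,\fq}=\phi$. Let $[\lambda]$ be the tautological character with values in $\dL[\dZ/p^m]$, and put
\[
\Theta\coloneqq\sum_\gamma\prod_v\Orb(\gamma,f'_v,[\lambda_v])\in\dL[\dZ/p^m].
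\]

\emph{The spectral side.} Let $\xi=\zeta^\lambda$. The value of $\Theta$ at $\zeta$ is the integral of the automorphic kernel of $f'$ over the adelic quotients of $H_1$ and $H_2$, against $\xi\circ\det$ and $\eta$. The unfolding is absolutely convergent, because $f'$ has regular semisimple support at $u$ \cite[Appendix A]{BP21a} and $|\xi|=1$. The function $f'$ is a combination of left translates of $f'_\tS\otimes\one$. So by Lemma \ref{le:data}(4), only $\Pi$ contributes to the kernel.

The Rankin--Selberg and Flicker--Rallis periods are Eulerian \cite[\S3]{Zha14b}. The value of $\Theta$ at $\zeta$ is therefore a constant times $\sL(\Pi\otimes\xi)$ times a product of normalized local relative characters. At $\tS\cup\infty$ the character $\xi$ is trivial, so these factors give a nonzero constant times $\cJ(f)=1$, by (R3). At $\fq$ the factor is $L(\frac12,\Pi_w\otimes\xi_w)^{-1}$, by Lemma \ref{le:tame}. At all other places it is $1$. If $\zeta\neq1$, then $\xi_w$ is ramified and the factor at $\fq$ is $1$. If $\zeta=1$, then $\sL(\Pi)=0$. Hence $\Theta=C_0\,\theta_\lambda(\Pi)$.

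\emph{The geometric side.} Suppose that $\gamma$ contributes to $\Theta$. By Lemma \ref{le:data}(3), the space $V_\gamma$ is totally positive definite and agrees with $V_n$ on $\tS$. The invariants of $\gamma$ then lie in a compact adelic set, so the sum is finite. Since stabilizers are trivial, the factor at $\tS\cup\infty$ is a scalar in $p^{-c}\dO$, with $c$ independent of $\gamma$. For the same reason, every other factor lies in $\dO[\dZ/p^m]$. At $\fq$ this uses that $\phi$ is left $J$-invariant, that $\vol(J)\phi$ is integral, and that $\lambda(\det J)=0$. This proves the integrality statements.

Let $\Sigma(\gamma)$ be the set of finite places where $V_\gamma$ and $V_n$ differ. It consists of inert places outside $\tS$, and its cardinality is odd by the product formula for discriminants. By (R2), the factor at each $v\in\Sigma(\gamma)$ lies in the augmentation ideal. So only those $\gamma$ for which $\Sigma(\gamma)$ is a single place $v$ contribute to $\partial\Theta$. They correspond to the double cosets $\delta$ in $G^{(v)}(F)$. By (R2) again, $\partial$ of the factor at $v$ is $\Int_v(\delta)\lambda(\varpi_v)$, and the augmentations of the other factors are the orbital integrals in \eqref{eq:iv}. The congruence follows from the Leibniz rule.
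\end{proof}

\section{Horizontal Gross--Zagier formula}

We keep the data of the previous section. For $j=1,2$, say that a subvariety of $X_K$ has \emph{type $j$} if it is contained in a finite union of images of varieties $Y_J$ under translations by elements $x$ with $x_u\in x_jI$. Hecke operators away from $u$ preserve the types.

For a place $v$ of $E$ not above $\tS$, the variety $X_K$ has a smooth projective model over the ring of integers of a finite unramified extension of $E_v$ \cite{RSZ20}. It is the fiber, over a fixed CM abelian variety $A_0$, of a moduli space of triples $(A_0,A_n,A_{n+1})$. For cycles $z,z'$ with disjoint supports, let $(z,z')_v$ be the intersection number of their closures over the maximal unramified extension.

\begin{lem}\label{le:intersection}
Subvarieties of types $1$ and $2$ are disjoint. Let $v$ be a place of $E$ not above $\tS$.
\begin{enumerate}
\item If $v$ is split over $F$, then their closures at $v$ are disjoint.
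\item If $v$ is inert over $F$, then $(Z(\phi_w),Z(\phi_2))_v=i_v$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are from \cite[\S8]{RSZ20}. We recall the argument for disjointness, to make clear that it allows any translation at the places above the residue characteristic $l$ of $v$.

A geometric point of a translate of $Y_J$, or of its closure, carries an $E$-linear quasi-isogeny $A_n\times A_0\to A_{n+1}$. A common point of the two types thus gives an $E$-linear quasi-automorphism $y$ of $A_n\times A_0$. On the Tate module at $u$, it acts as $g_n^{-1}g_{n+1}$ for some $g\in x_1Ix_2^{-1}$, up to conjugation by $H(F_u)$. Let $e\colon A_0\to A_n\times A_0$ be the inclusion. By regularity, $(e,ye,\dots,y^ne)$ is an $E$-linear quasi-isogeny $A_0^{n+1}\to A_n\times A_0$. In characteristic zero this is impossible, since the signatures differ. In characteristic $l$ with $v$ split, it is impossible because the $v$-parts of the two $l$-divisible groups have dimensions that differ by one.

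In case (2), the intersection lies in the basic locus. The Rapoport--Zink uniformization of that locus gives \eqref{eq:iv}; see \cite[\S8]{RSZ20} and \cite[\S9.5]{MZ}. Note that $l\neq q$, because $q$ splits completely in $E$. So $\phi_w$ and $\phi_2$ are unit functions above $l$. The projection formula for a smaller level away from $l$ then reduces our cycles to Hecke translates of the diagonal cycle, as treated there.
\end{proof}

Let $z_2\coloneqq Z(\phi_2)$, with support $D$. It is homologically trivial and does not depend on $i$. Let $k$ be a finite extension of $E$ or of some $E_v$. Let $z$ be a cycle of type $1$ on $X_{K,k}$, with coefficients in $\dO$, whose class in $\rH^{2n}(\ol X_K,\dO(n))$ vanishes. It has a class in the continuous relative cohomology $\rH^{2n}(X_{K,k},D_k;\dO(n))$. This class is geometrically trivial, since $\dim D=n-1$. The Hochschild--Serre spectral sequence therefore gives an element
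\begin{equation}\label{eq:relative}
\AJ_D(z)\in\rH^1\bigl(k,\rH^{2n-1}(\ol X_K,\ol D;\dO(n))\bigr)
\end{equation}
that lifts $\AJ(z)$. Its formation commutes with restriction, and takes traces of cycles to corestrictions.

Push out $\rH^{2n-1}(\ol X_K,\ol D;\dL(n))$ along the form $\rH^{2n-2}(\ol D,\dL(n))\to\dL(1)$ given by $z_2$. The result is the extension of $\dH$ by $\dL(1)$ with class $\AJ(z_2)$, up to a universal sign \cite[\S5]{Nek93}. By Lemma \ref{le:data}(1), \eqref{eq:poincare} and \eqref{eq:kappa}, this extension is the pullback of $\dN$ along $\varphi_{0*}\colon\dH\to\dV$, where
\[
\varphi_0\coloneqq\vol(K)\sum_j\ell^\vee(\phi_2\varphi_j^\vee)\,\varphi_j\in\pi^K.
\]
So \eqref{eq:relative} gives a class $\alpha(z)\in\rH^1(k,\dN)$ that lifts $\varphi_{0*}\AJ(z)$.

Put $z_0\coloneqq Z(\phi_1)$ and $z_w\coloneqq Z(\phi_w)$. We have $\ell(\phi_1\varphi_0)=\cJ(f)=1$. The vector $\varphi_0$ is spherical at $\fq$, so Lemma \ref{le:tame} gives $\ell(\phi_w\varphi_0)=P_w$. Thus, under $\dN\to\dV$,
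\begin{equation}\label{eq:images}
\alpha(z_0)\mapsto\kappa,\qquad\alpha(z_w)\mapsto P_w\cdot\kappa.
\end{equation}

Suppose that $k$ is a finite extension of $E_v$, with $v$ not above $\tS$. By purity, $\dN$ is unramified at $v$ and $\rH^1(k,\dN)=\rH^1(k,\dL(1))$. The valuation identifies this group with $\dL$. We use the standard description of the local height at a place of good reduction:
\begin{equation}\label{eq:index}
\val\alpha(z)=\varepsilon\cdot(z,z_2),
\end{equation}
where the intersection number is taken on the smooth model over $O_k$, and $\varepsilon$ is a universal sign. See \cite[\S2]{Bei87}, \cite[Appendix B]{LL21} and \cite[Appendix A]{DL24}.

\begin{lem}\label{le:norm}
There is a stable lattice $\dN^\circ\subseteq\dN$, independent of $i$, such that $\alpha(z_w)$ comes from a class $\alpha_w\in\rH^1(E,\dN^\circ)$ whose restriction to $E_w$ lies in $p^{m-c}\rH^1_{\mathrm{unr}}(E_w,\dN^\circ)$.
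\end{lem}

\begin{proof}
Let $J'=J^\fq J$, where $J^\fq=H(\dA_F^{\infty,\fq})\cap x_1K^\fq x_1^{-1}$ and $J$ is as in Lemma \ref{le:tame}. Then
\[
z_w=\vol(J^\fq)\sum_ja_j\,(x_1g_j)_*[Y_{J'}]\,t_1,
\]
and $\vol(J^\fq)$ does not depend on $i$. The determinant gives a morphism from $Y_{J'}$ to the spectrum of an abelian extension $E'/E$, whose Galois group is $\rU(1)(F)\backslash\rU(1)(\dA_F^\infty)/\det J'$. Units of $E$ of norm one are roots of unity. So the inertia group of $E'/E$ at $w$ surjects onto the quotient of $\mathbb F_q^\times$ by the roots of unity of $E$. Its order $e$ is thus divisible by $p^{m-c}$.

If we regard $Y_{J'}$ as a scheme over $E'$, the same formula defines a cycle $z'$ of type $1$ on $X_{K,E'}$ with trace $z_w$. By Lemma \ref{le:data}(1), the cycle $p^cz'$ has coefficients in $\dO$ and has trivial class in $\rH^{2n}(\ol X_K,\dO(n))$. By \eqref{eq:relative}, the class $\alpha(z')$ comes from some $\alpha'\in\rH^1(E',\dN^\circ)$, for a lattice $\dN^\circ$ independent of $i$. Let $\alpha_w$ be the corestriction of $\alpha'$.

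Let $w'\mid w$ be a place of $E'$. By Lemma \ref{le:intersection}(1) and \eqref{eq:index}, the restriction of $\alpha'$ to inertia at $w'$ is torsion. It is a homomorphism to $\dN^\circ$, so it is zero. Hence $\alpha'|_{E'_{w'}}$ is the restriction of an unramified class over the maximal unramified subextension of $E'_{w'}/E_w$. Its corestriction to $E_w$ is $e$ times an unramified class. Now sum over $w'$.
\end{proof}

\begin{theorem}\label{th:formula}
There is a constant $C\neq0$, depending only on $E/F$, $V_n$ and the Haar measures, with the following property. Let $\Pi$ be incoherent, and let $(\lambda_i)$ be a horizontal sequence with limit $g\in\cG$. If $\dV^g=0$, then
\[
\lim_{i\to\infty}\partial_{\lambda_i}\sL(\Pi)=C\cdot\det(1-g^{-1}\mid\dW)\cdot h_g(\kappa,\kappa^\vee).
\]
If $\kappa=0$, then the limit is $0$ for every $g\in\cG$.
\end{theorem}

\begin{proof}
Fix a cocycle $\widetilde\kappa$ that represents $\alpha(z_0)$, and enlarge $\dN^\circ$ so that it contains the values of $\widetilde\kappa$. Write $\dN^\circ\cap\dL(1)=R(1)$ for a fractional ideal $R$ of $\dO$, and let $\dV^\circ$ be the image of $\dN^\circ$ in $\dV$.

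By \eqref{eq:images}, the image of $\alpha_w-P_w\widetilde\kappa$ in $\rH^1(E,\dV^\circ)$ is torsion. Since $\rH^0(E,\dV)=0$, all such torsion is killed by one power $p^d$. By Kummer theory there is $y\in E^\times\otimes R$ whose image in $\rH^1(E,\dN^\circ)$ satisfies
\begin{equation}\label{eq:kummer}
y=p^d(\alpha_w-P_w\widetilde\kappa).
\end{equation}
We evaluate the terms of the reciprocity law $\sum_v\lambda_v(y)=0$ in $R/p^mR$.

\emph{The places $v\neq w$.} The places above $\tS$ contribute nothing, since $\lambda$ is trivial there. At the other places, \eqref{eq:index} gives
\[
\val_v(y)=\varepsilon p^d\bigl((z_w,z_2)_v-P_w\cdot(z_0,z_2)_v\bigr).
\]
The number $(z_0,z_2)_v$ vanishes outside a finite set that does not depend on $i$. For large $i$, the character $\lambda$ is trivial on that set. By Lemma \ref{le:intersection} and Proposition \ref{pr:analytic}, we obtain
\begin{equation}\label{eq:away}
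\lambda_w(y)\equiv-\varepsilon p^d\sum_{v\notin\tS\ \mathrm{inert}}i_v\cdot\lambda(\varpi_v)\equiv-\varepsilon p^dC_0\cdot\partial_\lambda\sL(\Pi)\mod p^{m-c}\dO.
\end{equation}

\emph{The place $w$.} We have $\val_w(y)=0$ by Lemma \ref{le:intersection}(1). So the Kummer cocycle of $y$ is unramified at $w$, and $y(\sigma)\equiv\lambda_w(y)\bmod p^mR$ by Definition \ref{de:horizontal}(2). Evaluating \eqref{eq:kummer} at $\sigma$ and using Lemma \ref{le:norm}, we get
\[
y(\sigma)\equiv-p^dP_w\cdot\widetilde\kappa(\sigma)\mod p^{m-c}\dN^\circ+(\sigma-1)\dN^\circ.
\]
Suppose that $\dV^g=0$. Then $\rho_\sigma$ is defined for large $i$ and tends to $\rho_g$, so $\rho_\sigma(\dN^\circ)\subseteq p^{-c}\dO$. Moreover $\rho_\sigma\circ(\sigma-1)=(q-1)\rho_\sigma$, and $p^m\mid q-1$. Applying $\rho_\sigma$ gives
\begin{equation}\label{eq:at}
\lambda_w(y)\equiv-p^dP_w\cdot\rho_\sigma(\widetilde\kappa(\sigma))\mod p^{m-c}\dO.
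\end{equation}
Compare \eqref{eq:away} with \eqref{eq:at} and let $i\to\infty$. By \eqref{eq:euler}, the formula follows with $C=\varepsilon/C_0$.

Finally suppose that $\kappa=0$. By Lemma \ref{le:conjugate}, the extension $\dN$ splits. So \eqref{eq:at} holds for every $g$, with $\rho_\sigma$ replaced by a fixed $\Gamma_E$-equivariant retraction $\rho$. The cocycle $\rho\circ\widetilde\kappa$ takes values in $\dL(1)$, so it vanishes at $g$.
\end{proof}

\begin{theorem}\label{th:criterion}
Let $\Pi$ be incoherent. If $\Pi$ has horizontal rank one, then $\kappa\neq0$. The converse holds under $(\dagger)$.
\end{theorem}

\begin{proof}
The first statement is the last assertion of Theorem \ref{th:formula}. For the converse, choose $g$ by Proposition \ref{pr:nondegenerate} with $\dW'=\dW$. Then apply Lemma \ref{le:sequence} and Theorem \ref{th:formula}.
\end{proof}

\begin{corollary}\label{co:selmer}
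Let $\Pi$ be incoherent.
\begin{enumerate}
\item Suppose that $n\geq2$ and that the chosen $p$-adic place of the coefficient field of $\Pi$ is admissible in the sense of \cite[Definition 8.1.1]{LTXZZ}. If $\Pi$ has horizontal rank one, then $\dim\rH^1_f(E,\dW)=1$.
\item If $(\dagger)$ holds and $\kappa\neq0$, then $L(\frac12,(\Pi_n\otimes\xi)\times\Pi_{n+1})\neq0$ for infinitely many characters $\xi$ of $p$-power order and prime conductor.
\end{enumerate}
\end{corollary}

\begin{proof}
The rank one theorem of \cite{LTXZZ} states that, at an admissible place, $\kappa\neq0$ implies $\dim\rH^1_f(E,\dW)=1$. Both parts now follow from Theorem \ref{th:criterion}.
\end{proof}

\begin{remark}\label{re:iwasawa}
In the setting of \cite[\S7]{Liu}, let $\kappa(\varphi)$ be the Iwasawa class of a test vector satisfying conditions (T1)--(T3) there. Let $\chi$ be a finite character of $\Gamma_{\mathtt P}$ that is ramified at every place of $\mathtt P$. By its construction and \cite[Proposition 4.12]{Liu}, the specialization of $\kappa(\varphi)$ corresponding to $\chi$ is a nonzero multiple of $\kappa_{\Pi_\chi}$. The constant $C$ is the same for all $\Pi_\chi$. So Theorem \ref{th:formula} is the counterpart of \cite[Conjecture 7.16]{Liu}, at every such $\chi$, for horizontal directions in place of the cyclotomic one. Under $(\dagger)$, Theorem \ref{th:criterion} shows that the twisted central values determine exactly which of these specializations are nonzero.
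\end{remark}

\section{Symmetric powers}

Let $\tau$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\dA_F)$ of parallel weight two, without complex multiplication. Let $\chi$ be a finite order character of $E^\times\dA_F^\times\backslash\dA_E^\times$. The symmetric powers of $\tau$ are automorphic \cite{NT}. Let $\Sigma_j$ be the base change of $\Sym^j\tau$ to $E$; it is cuspidal, conjugate self-dual and of minimal weight. Put $\Pi^{(n)}\coloneqq(\Sigma_{n-1}\otimes\chi)\boxtimes\Sigma_n$. Then
\begin{equation}\label{eq:factor}
L(s,\Pi^{(n)})=\prod_{k=1}^nL_k(s),\qquad L_k(s)\coloneqq L(s,\Sigma_{2k-1}\otimes\chi).
\end{equation}
Correspondingly $\dW=\bigoplus_{k=1}^n\dW_k$. Each $\dW_k$ is irreducible of dimension $2k$ and satisfies $\dW_k^\tc\simeq\dW_k^\vee(1)$. Any invariant form on it with values in $\dL(1)$ is alternating. So $(\dagger)$ holds if $\dV\simeq\dW$, which is known for $n=1$.

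\begin{lem}\label{le:shalika}
For each $k$ there is $\Omega_k\in\dC^\times$ with the following property. For every horizontal sequence and all large $i$, there is $\theta_k\in\dO[\dZ/p^m]$ whose value at each $\zeta$ is $L^{(w)}(\frac12,\Sigma_{2k-1}\otimes\chi\zeta^\lambda)/\Omega_k$. The superscript means that the Euler factor at $w$ is removed.
\end{lem}

\begin{proof}
The representation $\Sigma_{2k-1}$ is of symplectic type, so it has a Shalika model. Its period over $\GL_k\times\GL_k$ against a character $\xi(\det h_1/\det h_2)$ is Eulerian \cite{FJ93}. The local factors are $\int_{\GL_k}\mathcal S(\diag(h,1))\xi(\det h)\rd h$, for Shalika functions $\mathcal S$, and they equal the central $L$-factors for unramified data.

By the nonvanishing of the archimedean modular symbols \cite{JST}, there is a compactly supported cohomology class $\omega$ with constant coefficients on a locally symmetric space of $\GL_{2k}$ over $E$, with the following property. Its integrals over the cycles of $\GL_k\times\GL_k$ compute these periods, and the local factors at the archimedean and ramified places are nonzero for $\xi=\chi$. For large $i$, those factors are the same for $\xi=\chi\zeta^\lambda$. After scaling, we may assume that $\omega$ has coefficients in $\dO$.

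At $w$, apply to the spherical vector the function
\[
\phi=q^{-k^2}\sum_{X\in\fp^{-1}M_k(O)/M_k(O)}\psi(-\operatorname{tr}X)\,\one_{\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)\GL_{2k}(O)},
\]
where $\psi$ is the additive character of the Shalika model. This multiplies $\mathcal S(\diag(h,1))$ by the characteristic function of $1+\fp M_k(O)$. The local factor becomes $\vol(J)$ for every $\zeta$, where $J=\{(h_1,h_2)\in\GL_k(O)^2\mid h_1\equiv h_2\bmod\fp\}$. The function $\phi$ is left $J$-invariant, and $\lambda(\det h_1/\det h_2)=0$ on $J$. Decompose the support of $\phi$ into $J$-orbits. After division by $\vol(J)$, each orbit contributes the integral of $\omega$ over the cycle whose level at $w$ is the stabilizer, with the connected components weighted by $\chi[\lambda]$. Up to a volume factor independent of $i$, this lies in $\dO[\dZ/p^m]$.
\end{proof}

\begin{theorem}\label{th:sym}
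Suppose that $\Pi^{(n)}$ is incoherent. Suppose also that $L_1(\frac12)=0$, or that at least two of $L_1(\frac12),\dots,L_n(\frac12)$ vanish. Then, for every prime $p$,
\[
L'(\tfrac12,\Pi^{(n)})\neq0\ \Longrightarrow\ \kappa_{\Pi^{(n)}}\neq0.
\]
If $\dV\simeq\dW$, then the converse holds as well.
\end{theorem}

\begin{proof}
By \eqref{eq:factor}, the element $\theta_\lambda(\Pi^{(n)})$ is a nonzero constant, independent of $i$, times $\theta_1\cdots\theta_n$. The augmentation of $\theta_k$ is $\det(1-\sigma^{-1}\mid\dW_k)L_k(\frac12)/\Omega_k$.

Suppose first that two of the central values vanish. Then $L'(\frac12,\Pi^{(n)})=0$. Also $\theta_1\cdots\theta_n$ lies in the square of the augmentation ideal, so $\Pi^{(n)}$ does not have horizontal rank one. If $\dV\simeq\dW$, Theorem \ref{th:criterion} gives $\kappa_{\Pi^{(n)}}=0$.

Suppose now that $L_1(\frac12)$ is the only value that vanishes. The other factors have root number $+1$, so $\Pi^{(1)}$ is incoherent. By the Leibniz rule, there is a constant $C'\neq0$ such that
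\begin{equation}\label{eq:leibniz}
\partial_\lambda\sL(\Pi^{(n)})\equiv C'\cdot\partial_\lambda\sL(\Pi^{(1)})\prod_{k=2}^n\det(1-\sigma^{-1}\mid\dW_k)\mod p^{m-c}\dO.
\end{equation}
For $n=1$ the cycle is a CM divisor on a Shimura curve, and the Abel--Jacobi map is injective. So the Gross--Zagier formula of \cite{YZZ13} (see \cite{Xue19} for the unitary setting) gives
\[
\kappa_{\Pi^{(1)}}\neq0\iff L_1'(\tfrac12)\neq0\iff L'(\tfrac12,\Pi^{(n)})\neq0.
\]

Assume that these conditions hold. Apply Proposition \ref{pr:nondegenerate} to $\Pi^{(1)}$ with $\dW'=\bigoplus_{k=1}^n\dW_k$. By Theorem \ref{th:formula}, the right side of \eqref{eq:leibniz} has a nonzero limit along a horizontal sequence with limit $g$. So $\Pi^{(n)}$ has horizontal rank one, and $\kappa_{\Pi^{(n)}}\neq0$.

Conversely, assume that $\kappa_{\Pi^{(n)}}\neq0$ and $\dV\simeq\dW$. Then $\Pi^{(n)}$ has horizontal rank one by Theorem \ref{th:criterion}. By \eqref{eq:leibniz}, so does $\Pi^{(1)}$. Hence $\kappa_{\Pi^{(1)}}\neq0$.
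\end{proof}

\begin{remark}
Let $\tau$ come from an elliptic curve that is semistable over $E$, and let $\chi=1$. The local root number of $L_k$ is $(-1)^k$ at a complex place, and it does not depend on $k$ at a finite place. So the global root number depends only on the parity of $k$. The hypothesis on central values in Theorem \ref{th:sym} then holds for every incoherent $\Pi^{(n)}$ with $n\geq4$.
\end{remark}

\end{document}
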